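\documentclass[a4paper,11pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:formula}}
\newtheorem*{thmB}{Theorem \ref{thm:univ}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}\newcommand{\bH}{\mathbb H}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathscr A}\newcommand{\cB}{\mathscr B}\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}\newcommand{\cG}{\mathscr G}\newcommand{\cH}{\mathscr H}
\newcommand{\cM}{\mathscr M}\newcommand{\cN}{\mathscr N}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathscr R}\newcommand{\cW}{\mathscr W}
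\newcommand{\fa}{\mathfrak a}\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Cusp}{Cusp}\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\HC}{HC}\DeclareMathOperator{\HP}{HP}

\begin{document}
\title{The number of cuspidal representations of a $p$-adic group\\ and point counts of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a formula for the number of cuspidal representations of bounded depth of any semisimple group over a non-archimedean local field, in any residue characteristic $p$. It is an alternating sum of class numbers of finite groups. For split groups over $\bF_q((t))$ we then determine how this number can depend on $q$: the counting functions span the same space over $\bQ(q)$ as the point counts of all varieties over $\bF_p$. In particular, they are in general not polynomials in $q$.
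\end{abstract}

\section{Introduction}

For a finite group of Lie type one knows in advance how many representations a construction like that of Deligne and Lusztig \cite{DL} has to produce: as many as there are conjugacy classes. For $p$-adic groups the situation is different. In \cite{Iv}, Ivanov realized the unramified cuspidal representations of $\GL_2$ in the cohomology of affine Deligne-Lusztig varieties of higher level, as the first case of a construction intended for all reductive groups. His representations are indexed by admissible pairs, and the fact that none is missing is taken from the classification in \cite{BH}. Any extension to all groups and all cuspidal representations meets two questions. How many representations are there to be found? Can they be indexed by data as simple as admissible pairs? We answer the first question by a closed formula. We also show that the resulting numbers, unlike numbers of admissible pairs, are as complicated as point counts of arbitrary varieties.

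Let $F$ be a non-archimedean local field with residue field $k$ of characteristic $p$ and cardinality $q$, and let $G$ be a connected semisimple group over $F$. Representations are smooth and complex, and cuspidal means supercuspidal. For $r\geq0$ we write $c_r(G(F))$ for the number of irreducible cuspidal representations of $G(F)$ of depth at most $r$.

For $\GL_n$ the analogous numbers are known, cf.\ \cite{Ca}, \cite{BH2}. They form one side of Henniart's numerical Langlands correspondence \cite{He1}. For tame groups with $p$ prime to the order of the Weyl group, all cuspidal representations come from Yu's data \cite{Yu1}, \cite{Fi}. Two very recent preprints \cite{X1}, \cite{X2} classify cuspidal representations in general and give finite procedures which list those of bounded depth. Lapid and Shusterman \cite{LS} determine their asymptotic Plancherel mass. As far as we know, neither a closed formula for $c_r(G(F))$ nor the nature of its dependence on $q$ was known in general. Our formula uses no classification or construction of cuspidal representations.

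To state it, let $L$ be a Levi subgroup of $G$ with extended building $\cB_L$, and let $\Gamma$ be a group between $L(F)$ and its normalizer in $G(F)$. For $x\in\cB_L$ the quotient of the stabilizer $\Gamma_x$ by the Moy-Prasad subgroup $L_{x,r+}$ is finite. Writing $\cl$ for the number of conjugacy classes, put
\[ e_r(\Gamma)=\sum_\tau(-1)^{\dim\tau}\cl(\Gamma_x/L_{x,r+}). \]
Here $\tau$ runs through the $\Gamma$-orbits of open simplices in a sufficiently fine triangulation of $\cB_L$, and $x\in\tau$ (cf.\ Definition \ref{def:e}).

\begin{thmA}
For all $G$, $F$ and $r\geq 0$ one has
\[ c_r(G(F))=\sum_{G=M_0\supsetneq\dots\supsetneq M_d}(-1)^d\,e_r\Bigl(\bigcap_iN_{G(F)}(M_i)\Bigr), \]
where the sum is over the $G(F)$-conjugacy classes of chains of Levi subgroups, and $L=M_d$ in each term.
\end{thmA}

For split $G$ it follows that $c_r$ can be expressed by point counts of varieties over $k$ (Theorem \ref{thm:motivic}). Along the unramified extensions of $F$ it is therefore given by a formula of Lefschetz type (Corollary \ref{cor:lef}). Our second main result is a converse. Let $\cR$ be the space of $\bQ$-valued functions on the set of powers $q$ of $p$, two functions being identified if they agree for large $q$. It is a vector space over the field $\bQ(q)$ of rational functions.

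\begin{thmB}
Let $p$ be any prime and $r=\lceil p/2\rceil+1-1/p$. The following families span the same $\bQ(q)$-subspace of $\cR$:
\begin{itemize}
\item[(i)] the functions $c_r(G(\bF_q((t))))$, for $G$ a central quotient of a power of $\SL_p$;
\item[(ii)] the functions $c_{r'}(G(\bF_q((t))))$, for $G$ split semisimple and $r'\geq0$;
\item[(iii)] the functions $\sharp X(\bF_q)$, for $X$ a scheme of finite type over $\bF_p$.
\end{itemize}
\end{thmB}

Thus for $p=2$ every variety over $\bF_2$ appears in depth $3/2$, for groups built from $\GL_2$. For every $p$ there is a split group whose cuspidal representations of depth $\leq r$ cannot be indexed by data whose number is a polynomial in $q$, even if congruence conditions on $\log_p q$ are allowed (Corollary \ref{cor:porc}). The same holds over sufficiently ramified $p$-adic fields (Remark \ref{rem:padic}).

The proof of Theorem \ref{thm:formula} is local. It computes the Euler characteristic of the smooth dual of $\Gamma$ in two ways. The first starts from the chamber homology of Higson-Nistor and Schneider \cite{HN}, \cite{Sch}, whose relation to the Bernstein decomposition is studied in \cite{BHP}, \cite{Cr}. We isolate its part of depth $\leq r$ by treating depth as a Morse function. Lowering the depth by moving in the building is an idea of Moy and Prasad \cite{MP}. The second computation is a numerical form of the conjecture of \cite{ABPS}, proved for connected groups by Solleveld \cite{So}, building on Heiermann \cite{Hei}. We adapt their argument, since we need disconnected groups and a specific cocycle. The sum over chains is modelled on \cite{KR}. The form of Theorem \ref{thm:univ} and the use of von Staudt's constructions follow Belkale and Brosnan \cite{BB}. That the ramification of Heisenberg extensions is controlled by equations over the residue field is known from \cite{Ab}, \cite{GS}.

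We point out two limitations. The proof of Theorem \ref{thm:univ} uses the local Langlands correspondence for $\GL_p$. It also needs groups with many simple factors, and we do not know whether $c_r$ can fail to be polynomial on residue classes for a split simple group.

\subsection*{Outline of the paper}
Section \ref{sec:results} reduces Theorem \ref{thm:formula} to two propositions, which are proved in Sections \ref{sec:building} and \ref{sec:intertwining}. In Section \ref{sec:residue} we vary the residue field. Sections \ref{sec:groups} and \ref{sec:twists} count the cuspidal representations of central quotients of $\SL_p^N$, and Section \ref{sec:univ} deduces Theorem \ref{thm:univ}.

\section{Counting cuspidal representations}

In this section $G$ is an arbitrary connected semisimple group over $F$. Until Section \ref{sec:residue} we use the same letter for an algebraic group and its $F$-points.

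\subsection{Levi subgroups and filtrations}

A Levi subgroup is a Levi factor of a parabolic $F$-subgroup. Fix a Levi subgroup $L$ and a group $\Gamma$ with $L\subseteq\Gamma\subseteq N_G(L)$. The extended building $\cB_L$ is the union of the apartments in $\cB_G$ of the maximal split tori of $L$. The group $\Gamma$ acts on it properly, with compact quotient $Y$.

Let $L_{x,s}$ ($s>0$) and $L_{x,s+}$ ($s\geq0$) be the Moy-Prasad subgroups, formed with the minimal congruent filtration on tori (\cite{MP}, \cite{Yu2}, \cite{KP} Chapter 13). They are normal in $\Gamma_x$, they fix a neighbourhood of $x$, and their jumps are discrete. In any apartment through $x$, the group $L_{x,s}$ is generated by the $s$-th filtration subgroup of the minimal Levi subgroup and by the affine root subgroups $U_\psi$ with $\psi(x)\geq s$. For a suitably scaled invariant metric this gives:
\begin{itemize}
\item[(F1)] $L_{y,s+d(x,y)}\subseteq L_{x,s}$.
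\item[(F2)] If $y\in[x,z]$, then $L_{y,s+}$ lies in the group generated by $L_{x,s+}$ and $L_{z,s+}$.
\item[(F3)] If $y\in[x,z]$ is close enough to $x$, then $L_{y,s}\subseteq(L_{x,s}\cap L_{z,s})L_{x,s+}$.
\end{itemize}

An irreducible representation of $\Gamma$ has depth $\leq r$ if it has a non-zero vector fixed by some $L_{x,r+}$. Let $\Irr_r(\Gamma)$ be the set of these representations. Restriction to $L$ attaches to each of them a cuspidal support $(M,\sigma)$, which is unique up to $\Gamma$-conjugacy and has the same depth \cite{MP}. Let $\Cusp_r(\Gamma)$ be the subset where $M=L$.

The conjugacy classes of cuspidal supports of depth $\leq r$ form an affine complex variety $\Theta$. By the theory of the Bernstein centre \cite{Re} and the finiteness of $\Gamma/L$, the Hecke algebra of $\Gamma$ is a sum of ideals $\cH=\cH_{\leq r}\oplus\cH_{>r}$, and $\cH_{\leq r}$ is Morita equivalent to a finite $\bC[\Theta]$-algebra.

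\subsection{Definitions and results}\label{sec:results}

We write $\chi$ for the Euler characteristic with compact support. Integration of semialgebraic constructible functions against $\chi$ satisfies Fubini's theorem. Let $n_\Gamma$ be the constructible function on $\Theta$ which counts the irreducible representations with a given support, and put $\chi(\Irr_r(\Gamma))=\int_\Theta n_\Gamma\,d\chi$. Define $\chi(\Cusp_r(\Gamma))$ by integrating only over the components with $M=L$.

\begin{Def}\label{def:e}
Choose a $\Gamma$-invariant triangulation of $\cB_L$ such that $\Gamma_x$ and $L_{x,r+}$ are constant on each open simplex. Put
\[ e_r(\Gamma)=\sum_{\tau\bmod\Gamma}(-1)^{\dim\tau}\cl(\Gamma_x/L_{x,r+})\qquad(x\in\tau). \]
\end{Def}

To obtain such a triangulation, cut the reduced building along the hyperplanes $\psi=0$ and $\psi=r$, cut the central vector space into bounded cells in a $\Gamma$-invariant way, and subdivide the product barycentrically. The sum is an integral over $Y$ against $\chi$, so it does not depend on the choice.

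\begin{thm}\label{thm:formula}
For every $r\geq0$,
\[ c_r(G)=\sum_{G=M_0\supsetneq\dots\supsetneq M_d}(-1)^d\,e_r\Bigl(\bigcap_iN_G(M_i)\Bigr), \]
where the sum is over the conjugacy classes of chains of Levi subgroups, and $L=M_d$ in each term.
\end{thm}

The theorem rests on two computations of the same number.

\begin{prop}\label{prop:geom}
$\chi(\Irr_r(\Gamma))=e_r(\Gamma)$.
\end{prop}

\begin{prop}\label{prop:spec}
$\chi(\Irr_r(\Gamma))=\sum_M\chi(\Cusp_r(N_\Gamma(M)))$, where $M$ runs through the $\Gamma$-conjugacy classes of Levi subgroups of $L$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
The propositions give
\[ \chi(\Cusp_r(\Gamma))=e_r(\Gamma)-\sum_{M\neq L}\chi(\Cusp_r(N_\Gamma(M))). \]
Each pair $(M,N_\Gamma(M))$ is of the same kind as $(L,\Gamma)$, so we can iterate, starting from $L=\Gamma=G$. As $G$ is semisimple, $\Cusp_r(G)$ is finite and its Euler characteristic is $c_r(G)$.
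\end{proof}

Both propositions use periodic cyclic homology. Let $\Theta'$ be an affine variety and $A$ a finite $\bC[\Theta']$-algebra, and let $n_A$ count the simple $A$-modules over a point. Then $\HP_*(A)$ is finite-dimensional and
\begin{equation}\label{eq:kns}
\dim\HP_0(A)-\dim\HP_1(A)=\int_{\Theta'}n_A\,d\chi.
\end{equation}
Indeed, by \cite{KNS} (cf.\ also \cite{BN}) $A$ has a finite filtration by ideals such that each subquotient has the periodic cyclic homology $H^*(X_i,X_i')$ of a pair of affine varieties, and has its simple modules parametrized by $X_i\smallsetminus X_i'$.

\subsection{Euler characteristics I: the building}\label{sec:building}

Let $\Gamma^c=\bigcup_x\Gamma_x$. Denote by $I$, $S$, $B$ the maps in Connes' exact sequence. Since $\Gamma$ acts properly on the affine building $\cB_G$, the following holds (\cite{BlB}, \cite{HN} \S\S6--7; cf.\ also \cite{Sch}, \cite{Cr}).
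\begin{itemize}
\item[(H1)] $\HH_*(\cH)=H_*(\Gamma,\cH)$, the smooth group homology for the conjugation action. It vanishes in large degrees.
\item[(H2)] The cyclic complex of $\cH$ is the sum of a compact and a non-compact part. The compact part has Hochschild homology $H_*(\Gamma,C_c^\infty(\Gamma^c))$, and $B$ vanishes on it. The non-compact part has no periodic cyclic homology.
\end{itemize}

Take a triangulation as above. Fixed point sets in $\cB_L$ are convex, so the complex with terms $\bigoplus_{\dim\tau=j}C^\infty(\Gamma_\tau)$ is a projective resolution of $C^\infty_c(\Gamma^c)$. Its coinvariants form the complex
\[ C_j=\bigoplus_{\tau\bmod\Gamma,\ \dim\tau=j}R(\Gamma_\tau), \]
where $R(\cdot)$ is the complex span of the irreducible characters and the boundary is given by induction.

The \emph{depth at $x$} of $\rho\in\Irr(\Gamma_x)$ is the least $s\geq0$ such that $\rho$ is trivial on $L_{x,s+}$. We call $\rho$ \emph{critical} if its depth $s$ is positive and $\rho$ occurs in no irreducible representation of $\Gamma$ of depth $<s$. Refine the triangulation so that $L_{x,s+}$, and $L_{x,s}$ if $s>0$, are constant on open simplices. Let $C^{\leq s}\subseteq C$ be spanned by the representations of depth $\leq s$, and $C^s$ by the critical ones of depth $s$. These are subcomplexes, because $L_{x,s+}\subseteq L_{y,s+}$ and $L_{y,s}\subseteq L_{x,s}\subseteq\Gamma_y$ for $y$ near $x$. Their homology does not change under subdivision.

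\begin{lm}\label{lm:morse}
The natural map $H_*(C^{\leq r})\oplus\bigoplus_{s>r}H_*(C^s)\to H_*(C)$ is bijective.
\end{lm}

We first deduce the proposition and prove the lemma afterwards.

\begin{proof}[Proof of Proposition \ref{prop:geom}]
For an algebra $A$ whose Hochschild homology vanishes in large degrees put
\[ \Phi_j(A)=I(\HH_j(A))\cap\bigcap_iS^i\HC_{j+2i}(A). \]
The kernels of the powers of $S$ give a finite filtration of $\HP_*(A)$ with quotients $\Phi_j(A)$. By (H2), the map $I$ is an isomorphism
\[ H_j(C)\xrightarrow{\ \sim\ }\Phi_j(\cH)=\Phi_j(\cH_{\leq r})\oplus\Phi_j(\cH_{>r}). \]
Replacing each $\rho$ by its simple ideal in $C^\infty(\Gamma_\tau)$ lifts $C^{\leq r}$ and $C^s$ to $\Gamma$-stable subcomplexes of the resolution. The augmentation maps the first into $\cH_{\leq r}$ and, for $s>r$, the second into $\cH_{>r}$. So the isomorphism maps $H_j(C^{\leq r})$ into the first summand and $\bigoplus_{s>r}H_j(C^s)$ into the second. By Lemma \ref{lm:morse}, $H_j(C^{\leq r})\cong\Phi_j(\cH_{\leq r})$. The Euler characteristic of $C^{\leq r}$ is $e_r(\Gamma)$, and we conclude by \eqref{eq:kns}.
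\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:morse}]
\emph{Step 1: a criterion.} Let $\rho\in\Irr(\Gamma_x)$ have depth $s>0$ and let $D$ be a small open ball around $x$. We claim that $\rho$ is non-critical if and only if it has a non-zero $L_{y,s}$-fixed vector for some $y\in D$.

If it has one, then any irreducible quotient of its compact induction to $\Gamma$ contains $\rho$ and has depth $<s$. Conversely, an irreducible representation of depth $<s$ is spanned by vectors fixed by the various $L_{z,s}$. If it contains $\rho$, one of these vectors has a non-zero $\rho$-component. This component is fixed by $L_{x,s}\cap L_{z,s}$ and by $L_{x,s+}$, and (F3) gives the claim.

\emph{Step 2: a sheaf.} Define a sheaf $\cF$ on $Y\times[0,\infty)$ as follows. Its stalk at $(x,s)$ is the span $R(\Gamma_x)_s$ of the characters of depth $s$ at $x$. An element $f$ of this stalk extends to the nearby points $(y,t)$ as the component of depth $t$ of $f|_{\Gamma_y}$. By (F1), the constituents of $f|_{\Gamma_y}$ have depth within $d(x,y)$ of $s$.

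Over an open simplex $\tau$, the sheaf $\cF$ is the sum over $\rho\in\Irr(\Gamma_\tau)$ of the constant sheaves on the graphs of the depth functions. Each depth function is a maximum of finitely many affine functions, and only finitely many graphs meet a bounded region. Hence $\cF$ is constructible.

By Frobenius reciprocity, $H^*(Y\times[0,s],\cF)$ is dual to $H_*(C^{\leq s})$. Likewise $H_*(C^s)$ is dual to $H^*(Y,\cF^s)$, where $\cF^s$ is the quotient of $\cF|_{Y\times\{s\}}$ by the span of the non-critical characters. Since $Y$ is compact, constructibility shows that for small $\varepsilon>0$ the cohomology is unchanged on passing from $[0,s+\varepsilon]$ to $[0,s]$, and from $[0,s)$ to $[0,s-\varepsilon]$.

Let $s>0$ and put $\cG=i^!(\cF|_{Y\times[0,s]})$, where $i$ is the inclusion of $Y\times\{s\}$. We will show that
\begin{equation}\label{eq:qis}
\cG\longrightarrow i^*\cF\longrightarrow\cF^s\quad\text{is a quasi-isomorphism.}
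\end{equation}
Granting this, the long exact sequence for cohomology with supports gives, after dualizing, $H_*(C^{\leq s})=H_*(C^{\leq s-\varepsilon})\oplus H_*(C^s)$. The jumps are discrete by constructibility, and $H_*(C)=\varinjlim_sH_*(C^{\leq s})$. The lemma follows.

\emph{Step 3: the stalks.} Fix $x$. Choose $\varepsilon<s/2$ such that the filtration at $x$ has no jump in $[s-2\varepsilon,s+2\varepsilon]$ except possibly $s$. Put $J=(s-\varepsilon,s+\varepsilon)$. Let $D$ be a ball around $x$ of radius $<\varepsilon$, so small that $L_{x,s}$ fixes it pointwise and $\Gamma_x\backslash D$ embeds into $Y$. The stalk $\cG_x$ is the limit, as $\varepsilon$ and $D$ shrink, of the fibres of
\begin{equation}\label{eq:stalk}
R(\Gamma_x)_s\longrightarrow R\Gamma\bigl((\Gamma_x\backslash D)\times(s-\varepsilon,s),\cF\bigr).
\end{equation}
By (F1), an irreducible representation of $\Gamma_y$ with $y\in D$ has its depth in $J$ if and only if it is trivial on $L_{x,s+}$ and non-trivial on $L_{x,s}$. So over $(\Gamma_x\backslash D)\times J$ the sheaf $\cF$ is a direct sum indexed by the $\Gamma_x$-orbits of non-trivial irreducible representations $\theta$ of $L_{x,s}/L_{x,s+}$.

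Fix $\theta$ and let $K\subseteq\Gamma_x$ be its stabilizer. Write $R(K_y|\theta)$ for the span of the characters of $K_y$ lying over $\theta$. By Clifford theory the $\theta$-summand of $\cF$ is the direct image from $(K\backslash D)\times J$ of the sheaf formed by the spaces $R(K_y|\theta)$, graded by the depth of the induced representations of $\Gamma_y$. This depth is $<s$ exactly when $y$ lies in the open set
\[ D_\theta=\{y\in D:\theta\text{ is trivial on }L_{y,s}\}. \]
Thus the $\theta$-summand of the target of \eqref{eq:stalk} computes the cohomology of $K\backslash D_\theta$ with coefficients $y\mapsto R(K_y|\theta)$. Regarding characters as class functions, we identify this cohomology with the $\theta$-part of
\[ \Bigl(\bigoplus\nolimits_{g\in K/L_{x,s+}}H^*(D_\theta^g,\bC)\Bigr)^K. \]

The set $D_\theta$ is the increasing union, over $s-\varepsilon<t<s$, of the sets of $y\in D$ with $\theta$ trivial on $L_{y,t+}$. These sets are $K$-stable, closed in $D$, and convex by (F2). If one of them is non-empty, its point nearest to $x$ is fixed by $K$. So if $D_\theta\neq\emptyset$, all $D_\theta^g$ are non-empty and convex, and the $\theta$-summand of \eqref{eq:stalk} is an isomorphism. If $D_\theta=\emptyset$, its target is zero. By Step 1 this happens exactly when the representations of $\Gamma_x$ over $\theta$ are critical. This proves \eqref{eq:qis}.
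\end{proof}

\subsection{Euler characteristics II: intertwining operators}\label{sec:intertwining}

Fix a Levi subgroup $M\subseteq L$, and put $N=N_\Gamma(M)$ and $\fa=X^*(M)_F\otimes\bR$. Write $\sigma_\lambda$ for the unramified twist of $\sigma$ by $\lambda\in\fa_\bC$. Fix a unitary irreducible cuspidal representation $\sigma$ of $M$, with stabilizer $W\subseteq N/M$. The group $W$ acts faithfully on $\fa$, since $M$ is the centralizer in $G$ of its split centre.

We recall the twisted graded Hecke algebras (\cite{Lu}, \cite{So}). Let $\Sigma\subset\fa$ be a $W$-stable root system whose Weyl group $W^0$ lies in $W$, and let $x_\alpha$ be the coroots, viewed as linear forms on $\fa_\bC$. Then $W=W^0\rtimes W^1$, where $W^1$ is the stabilizer of a positive system. Let $\natural$ be a $2$-cocycle inflated from $W^1$, and $\kappa\colon\Sigma\to\bR$ a $W$-invariant function. Denote the standard basis of $\bC[W,\natural]$ by $\iota_w$. The algebra $\bH(\kappa)\subset\bC(\fa_\bC)\rtimes\bC[W,\natural]$ is generated by $\bC[\fa_\bC]$, the elements $T_w=\iota_w$ for $w\in W^1$, and the elements
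\[ T_s=1+(1-\kappa_\alpha/x_\alpha)(\iota_s-1)\qquad(s=s_\alpha\text{ simple}). \]
The products $T_w$ ($w\in W$) span a copy of $\bC[W,\natural]$ and form a basis over $\bC[\fa_\bC]$. Let $n_\kappa(\lambda)$ be the number of simple $\bH(\kappa)$-modules with central character $W\lambda$.

\begin{lm}\label{lm:local}
There are $\Sigma$, $\natural$ and $\kappa$ such that $n_\Gamma(\sigma_\lambda)=n_\kappa(\lambda)$ and $n_N(\sigma_\lambda)=n_0(\lambda)$ for all $\lambda\in\fa$.
\end{lm}

\begin{lm}\label{lm:deform}
The integral $\int_{\fa/W}n_\kappa\,d\chi$ does not depend on $\kappa$.
\end{lm}

\begin{proof}[Proof of Proposition \ref{prop:spec}]
We have to show that $n_\Gamma$ and $n_N$ have the same integral over $\Cusp_r(M)/N$. Every element of $\Cusp_r(M)$ is uniquely of the form $\sigma_\lambda$ with $\sigma$ unitary and $\lambda\in\fa$. The fibres of the semialgebraic map $N\sigma_\lambda\mapsto N\sigma$ are the spaces $\fa/W$. On each fibre the two integrals agree by the lemmas.
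\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:local}]
Let $\Omega\subset\fa_\bC$ be a $W$-stable convex tube around $\fa$, so thin that $\Omega/W$ embeds into the space of cuspidal supports. Let $\cO$ be its ring of holomorphic functions, with fraction field $\cM$. For a parabolic subgroup $Q\subseteq L$ with Levi factor $M$, let $I_Q(\lambda)$ be the normalized induction of $\sigma_\lambda$ from $Q$ to $\Gamma$. Fix one such subgroup $P$.

We use the following results of Harish-Chandra and Silberger (\cite{Si1} \S5.4, \cite{Si2}, \cite{Wa} Chapter IV; they are collected in \cite{Hei} \S1). The standard intertwining operator $J_{Q'|Q}$ is a product of rank one operators, one for each reduced root $\alpha$ which is positive for $Q$ and negative for $Q'$. The composite of the two opposite rank one operators is a scalar function $j_\alpha=j_{-\alpha}$, which is positive on the imaginary axis. Let $\Sigma$ be the set of $\alpha$ for which $j_\alpha$ has a pole at $0$. After rescaling, $\Sigma$ is a root system whose Weyl group lies in $W$. After shrinking $\Omega$:
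\begin{itemize}
\item For $\alpha\notin\Sigma$, the rank one operators are holomorphic isomorphisms on $\Omega$. We put $\kappa_\alpha=0$.
\item For $\alpha\in\Sigma$, their only singularity on $\Omega$ is a simple pole along $x_\alpha=0$. On this hyperplane the rank one induced representation is irreducible. The function $j_\alpha$ is a unit times $1-\kappa_\alpha^2/x_\alpha^2$, for some $\kappa_\alpha>0$.
\end{itemize}

\emph{Step 1: normalization.} Write $j_\alpha=(1-\kappa_\alpha^2/x_\alpha^2)u_\alpha^2$ with $u_\alpha\in\cO^\times$ and $u_\alpha(0)>0$. Divide each rank one operator by $(1+\kappa_\alpha/x_\alpha)u_\alpha$. The resulting operators $R_{Q'|Q}$ are transitive in $Q,Q'$.

For $w\in W$ choose a representative $n_w\in N$ and an isomorphism $n_w\sigma\cong\sigma$. These choices define Clifford's cocycle $\natural$ of $\sigma$. Together with left translation they give isomorphisms $l_w\colon I_P(\lambda)\to I_{wP}(w\lambda)$. Put $\iota_w=R_{P|wP}\,l_w$ and $J_w=J_{P|wP}\,l_w$, acting on meromorphic sections. The normalizing factors are $W$-equivariant. Hence, up to inverting $\natural$, which affects none of our counts,
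\[ \iota_w\iota_{w'}=\natural(w,w')\,e^{h_{w,w'}}\iota_{ww'}. \]
Here $h_{w,w'}$ is a real affine function of $\lambda$. It comes from Haar measures and from the values of unramified characters on $n_wn_{w'}n_{ww'}^{-1}$. A cocycle of a finite group with values in a real vector space is a coboundary, so after rescaling $h=0$.

Let $s=s_\alpha$ be simple for the positive system of $\Sigma$ defined by $P$. Then $\iota_s$ is conjugate by a holomorphic isomorphism to an operator induced from rank one. Along $x_\alpha=0$ it is therefore a scalar with constant square. We rescale so that this scalar is $1$. The central extension $\{\bC^\times\iota_w\}$ of $W$ acts on $I_P(0)$, and the preimage of $W^0$ acts by scalars. The elements of this preimage which act trivially form a normal subgroup lifting $W^0$. So we may assume that $\natural$ is inflated from $W^1$.

For $\lambda\in\fa$, the stabilizer of $\sigma_\lambda$ in $N/M$ is $W_\lambda$. The positive character of $M$ given by $\lambda$ extends to the preimage of $W_\lambda$, because $H^2(W_\lambda,\bR_{>0})=0$. Clifford theory now gives $n_N(\sigma_\lambda)=\sharp\Irr\bC[W_\lambda,\natural]=n_0(\lambda)$.

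\emph{Step 2: an endomorphism algebra.} Let $\Pi$ be the space of holomorphic sections of $I_P(\lambda)$ over $\Omega$, and $\cE$ the algebra of its $\cO^W$-linear $\Gamma$-endomorphisms. Let $M^1\subseteq M$ be the subgroup generated by the compact subgroups. Bernstein's module $\Ind_P^\Gamma(\sigma\otimes\bC[M/M^1])$ is finitely generated and projective \cite{Re}, and $\Pi$ is a direct summand of its extension of scalars to $\cO^W$. Hence the simple $\cE$-modules over $W\lambda$ correspond to the irreducible quotients of the representations $I_P(w\lambda)$, $w\in W$.

Every irreducible representation with support $\sigma_\lambda$ is such a quotient. Indeed, it is a quotient of some $I_Q(\lambda)$. If $w\in W^0$ is such that $wQ$ and $P$ define the same positive system in $\Sigma$, then $I_Q(\lambda)\cong I_{wQ}(w\lambda)\cong I_P(w\lambda)$. It remains to prove that $\cE=\bigoplus_w\cO T_w$.

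\emph{Step 3: a basis.} For $w\in W^1$ the operator $\iota_w$ is holomorphic. For simple $s$ we have $T_s=uJ_s+\kappa_\alpha/x_\alpha$ with $u\in\cO^\times$. The only possible pole is along $x_\alpha=0$, and it cancels since $\iota_s=1$ there. So all $T_w$ lie in $\cE$.

Put $d(w)=\dim(Pn_w^{-1}P/P)$. This counts, with multiplicities, the root hyperplanes between the chambers of $P$ and $wP$. It decreases under reflection in a separating hyperplane belonging to $\Sigma$. Multiplying along a reduced expression, we obtain
\begin{equation}\label{eq:tri}
T_w\in\cO^\times J_w+\sum\nolimits_{d(w')<d(w)}\cM J_{w'}.
\end{equation}

Let $T\in\cE$. By Galois theory for $\cM/\cM^W$, it is a sum of $w$-semilinear $\Gamma$-maps on meromorphic sections. As $I_P(\lambda)$ is generically irreducible, $T=\sum g_wJ_w$ with $g_w\in\cM$. Take $w$ with $g_w\neq0$ and $d(w)$ maximal. The value $(J_{w'}f)(1)$ is an integral of $f$ over the cell $Pn_{w'}^{-1}P/P$. Choose a section $f$ which vanishes on the other cells of dimension $\leq d(w)$ and has small compact support in the cell of $w$. Then $(Tf)(1)=g_w\cdot(J_wf)(1)$. The last factor is holomorphic and can be made non-zero at any given point of $\Omega$. Thus $g_w\in\cO$. Using \eqref{eq:tri} we subtract an element of $\cO T_w$, and conclude by induction.
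\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:deform}]
Filter $\bH(\kappa)$ by polynomial degree. The degree zero part is $\bC[W,\natural]$. The associated graded algebra is $\bH(0)$, whose Hochschild homology vanishes in large degrees. In this situation Block's theorem \cite{Bl} gives $\HP_*(\bH(\kappa))\cong\HP_*(\bC[W,\natural])$. By \eqref{eq:kns}, the integral of $n_\kappa$ over $\fa_\bC/W$ is independent of $\kappa$.

Let $\xi\in\fa$ be dominant and $\lambda\in\fa$. If $x_\alpha(\xi)\neq0$, then $x_\alpha$ and $x_\alpha\pm\kappa_\alpha$ do not vanish at $\lambda+i\xi$. Lusztig's reduction (\cite{Lu} \S8) therefore gives $n_\kappa(\lambda+i\xi)=n^\xi_\kappa(\lambda)$, where $n^\xi_\kappa$ belongs to the algebra built from $W_\xi$ and the roots with $x_\alpha(\xi)=0$. Integrating first over the real part, we find that $\int_{\fa_\bC/W}n_\kappa\,d\chi$ is the sum of $(-1)^{\dim\fa^W}\int_{\fa/W}n_\kappa\,d\chi$ and a fixed linear combination of the integrals $\int_{\fa/W_\xi}n_\kappa^\xi\,d\chi$ with $W_\xi\neq W$. The lemma follows by induction on $\sharp W$.
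\end{proof}

\subsection{Variation of the residue field}\label{sec:residue}

Assume now that $G$ is split. Let $F_n/F$ be the unramified extension of degree $n$, with residue field $k_n$.

\begin{thm}\label{thm:motivic}
For each $r\geq 0$ there are schemes $X^\pm$ of finite type over $k$ and a polynomial $P\in\bZ[T]$ such that for all $n\geq1$ one has $P(q^n)\neq0$ and
\[ P(q^n)\,c_r(G(F_n))=\sharp X^+(k_n)-\sharp X^-(k_n). \]
\end{thm}

\begin{proof}
Every chain is conjugate to one whose members contain a fixed split maximal torus $S$. For such a chain $Y$ is the quotient of the apartment of $S$ by $\Gamma\cap N_G(S)$. So the classes of chains and of simplices in Theorem \ref{thm:formula} can be indexed independently of $n$.

Fix a chain and a point $x$ of the apartment, and form $\Gamma_x/L_{x,r+}$ over the completed maximal unramified extension of $F$. This is the group of $\bar k$-points of an affine algebraic group $H$ over $k$, up to perfection. Its identity component comes from the smooth models of \cite{Yu2}. Its components are represented by elements of $N_G(S)(F)$. By Lang's theorem $H(k_n)$ is the corresponding finite group over $F_n$.

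The reductive quotient of $H^\circ$ is split and every component has a rational point, so $\sharp H(k_n)$ is a polynomial in $q^n$. Finally, $\sharp H(k_n)\cdot\cl(H(k_n))$ is the number of $k_n$-points of the scheme of commuting pairs in $H$. Now multiply the formula of Theorem \ref{thm:formula} by the product of the orders $\sharp H(k_n)$.
\end{proof}

\begin{cor}\label{cor:lef}
For large $n$ one has $c_r(G(F_n))=\sum_ia_i\beta_i^n$, a finite sum with constant coefficients in which each $\beta_i$ is a $q$-Weil number times a power of $q$.
\end{cor}

\begin{proof}
By the Lefschetz trace formula, $P(q^n)c_r(G(F_n))$ is a linear combination of $n$-th powers of Weil numbers. An integer-valued quotient of two linear recurrences is a linear recurrence \cite{vdP}. So $c_r(G(F_n))=\sum_ia_i(n)\beta_i^n$ with polynomials $a_i$. Group the terms by their degree in $n$ and by the coset $\beta_iq^\bZ$. Multiplication by $P(q^n)$ preserves these groups and kills none of them, which gives the claim.
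\end{proof}

\section{Computations for groups of type $A_{p-1}$}

In this section $F=k((t))$ and $\fp=tk[[t]]$, and we put
\[ m=\lceil p/2\rceil,\qquad r=m+1-1/p. \]
Note that $m+1\leq p$. We compute $c_r$ for the central quotients of $\SL_p^N$ and prove Theorem \ref{thm:univ}.

\subsection{Notation and reduction to $\GL_p$}\label{sec:groups}

Let $U^j=1+\fp^j$. The level of a character of $F^\times$ is the least $j\geq0$ such that it is trivial on $U^{j+1}$. Let $V$ be the group of characters of level $\leq m$ and of order dividing $p$. Fix a non-trivial character of $\bF_p$ and let $\psi$ be its composite with $\Tr_{k/\bF_p}$. By Schmid's formula (\cite{Se} XIV \S5) the elements of $V$ are the characters
\[ y\mapsto\psi(\Res(a\,dy/y)),\qquad a=a_0+a_1t^{-1}+\dots+a_mt^{-m}, \]
with $a_i\in k$ and $a_0$ taken modulo elements of trace zero. This character belongs to the extension $x^p-x=a$. We identify it with $a$, and write $\bar a=a-a_0$.

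The subgroup $V_0=\{a_0=0\}$ consists of all characters of level $\leq m$ which are trivial on $t^\bZ k^\times$, because $U^1/U^{m+1}$ has exponent $p$. We have $\sharp V=pq^m$ and $\sharp V_0=q^m$.

Let $\cA$ be the set of irreducible cuspidal representations of $\GL_p(F)$ of depth $\leq r$ with central character in $V_0$. The group $V$ acts on $\cA$ by twisting and preserves central characters.

\begin{Def}
Let $\cW=V\oplus V\oplus V_0$. For $w=(a,b,\omega)\in\cW$, let $\nu(w)$ be the number of $\pi\in\cA$ which are fixed by $a$ and $b$ and have central character $\omega$.
\end{Def}

For a subspace $A\subseteq\bF_p^N$ let $G_A=\SL_p^N/Z_A$, where $Z_A\subseteq\mu_p^N$ is the annihilator of $A$.

\begin{lm}\label{lm:sum}
$\displaystyle c_r(G_A(F))=(\sharp V)^{-\dim A}\sum_{(w_i)\in A\otimes\cW}\ \prod_{i=1}^N\nu(w_i)$.
\end{lm}

\begin{proof}
Lift $A$ to a direct summand $\Lambda\subseteq\bZ^N$, and let $Z\subseteq\mathbb G_m^N$ be the subtorus annihilated by $\Lambda$. Put $\tilde G=\GL_p^N/Z$ and $D=\mathbb G_m^N/Z$. The determinant gives an exact sequence $1\to G_A\to\tilde G\to D\to1$. As the tori are split, it is exact on $F$-points and on the filtration subgroups of index $r+$. An irreducible representation $\tilde\pi$ of $\tilde G(F)$ is a tuple $(\pi_i)$ whose central characters lie in $\Lambda\otimes\mathrm{Hom}(F^\times,\bC^\times)$, the character group of $D(F)$.

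Every irreducible representation of $G_A(F)$ occurs in the restriction of some $\tilde\pi$, which is unique up to twist by a character of $D(F)$, and cuspidality is preserved. The restriction has multiplicity one, since this holds already on $\SL_p(F)^N$. The number of its constituents is therefore the order of the group $X(\tilde\pi)$ of twists fixing $\tilde\pi$. For these facts see \cite{Ta} \S\S1--2 and \cite{He2}.

The constituents have depth $\leq r$ if and only if some twist of $\tilde\pi$ has. Indeed, the abelian group $D_{r+}$ acts on the $(G_A)_{x,r+}$-fixed vectors, and any eigencharacter can be twisted away.

The character group of $t^\bZ k^\times$ is $p$-divisible, so a further twist puts all $\pi_i$ in $\cA$. Their central characters then lie in $A\otimes V_0$. The twists which carry one such tuple to another are those in $A\otimes V$. Summing $\sharp X(\tilde\pi)$ over the orbits gives
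\[ c_r(G_A(F))=\frac1{\sharp(A\otimes V)}\sum_{\tilde\pi}\bigl(\sharp X(\tilde\pi)\bigr)^2. \]
The last sum counts the triples $(\tilde\pi,a,b)$ with $a,b\in X(\tilde\pi)$, which is the assertion.
\end{proof}

\subsection{Self-twists and central characters}\label{sec:twists}

To $w=(a,b,\omega)\in\cW$ we attach the matrix
\[ [w]=\begin{pmatrix}a_m&a_{m-1}\\ b_m&b_{m-1}\end{pmatrix}\ \text{ if } p>2,\qquad
[w]=\begin{pmatrix}a_1&a_1+b_1+\omega_1\\ a_1+b_1+\omega_1&b_1\end{pmatrix}\ \text{ if } p=2. \]
This is an $\bF_p$-linear surjection onto the space of all, resp.\ all symmetric, $2\times2$ matrices over $k$. For $p>2$ we call $w$ \emph{singular} if $\det[w]=0$ and $\omega=0$. For $p=2$ we call $w$ \emph{singular} if $\det[w]=0$, and \emph{nuclear} if $a_1=b_1=0$.

\begin{prop}\label{prop:nu}
There is a finite set of polynomials in $\bQ[T]$, depending only on $p$, and for all $q$ and $w\in\cW$ a member $f_w$ of this set, such that:
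\begin{itemize}
\item[(i)] $\nu(w)=f_w(q)$;
\item[(ii)] $w$ is singular if and only if $f_w(1)=1-1/p$;
\item[(iii)] for $p=2$, $w$ is nuclear if and only if $\deg f_w=2$.
\end{itemize}
\end{prop}

\begin{proof}
We use the local Langlands correspondence \cite{LRS}. It respects twists, matches central characters with determinants, and preserves depth \cite{Yu3}. A cuspidal representation is fixed by $0\neq c\in V$ if and only if its parameter is $\Ind_E^F\theta$, where $E$ belongs to $c$ and $\theta$ is a character of $E^\times$ which is not Galois invariant. Here $\theta$ is unique up to Galois conjugacy. The central character is $\delta\cdot\theta|_{F^\times}$, where $\delta\in V$ is $0$ for $p>2$ and $c$ for $p=2$.

If $c$ has level $s\geq1$, the Herbrand function of $E/F$ takes $r$ to
\[ l=p(m+1)-1-(p-1)s. \]
So the depth is $\leq r$ if and only if $\theta$ is trivial on $U_E^{l+1}$. Moreover $N_{E/F}(U_E^{l+1})=U^{m+1}$.

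Below $\mathbf 1(\cdot)$ is $1$ or $0$ according as the condition holds or not. We distinguish cases by the span $\langle a,b\rangle$.

\emph{Case 1: $\langle a,b\rangle=\langle c\rangle$ with $c$ of level $s\geq1$.} We have $F^\times\cap U_E^{l+1}=U^{m+2-s}$ and $[E^\times:F^\times U_E^{l+1}]=pq^{l-m-1+s}$. The invariant characters are the $\mu\circ N_{E/F}$ with $\mu$ of level $\leq m$. Their restriction to $F^\times$ is $\mu^p$, which is trivial on $U^1$. So they occur only if $\omega=\bar\delta$, and then there are $q^m$ of them. Dividing by the order of the Galois group we get
\[ f_w=T^{l-m-1+s}\,\mathbf 1(\omega-\bar\delta\text{ has level}\leq m+1-s)-\tfrac1pT^m\,\mathbf 1(\omega=\bar\delta). \]

\emph{Case 2: $\langle a,b\rangle$ is the group of unramified characters in $V$.} The same count gives
\[ f_w=f^{\rm nr}_\omega:=\tfrac1p\Bigl(T^{(p-1)m}\,\frac{T^p-1}{T-1}-T^m\,\mathbf 1(\omega=0)\Bigr). \]

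\emph{Case 3: $a=b=0$.} To Case 2 we must add the representations without unramified self-twist. By \cite{Ca} these are the twists of the representations of depth $j/p$ with $p\nmid j$. Let $\mathfrak K$ be the normalizer of an Iwahori subgroup, with standard filtration $\mathfrak U^j$. By \emph{loc.\ cit.}, the representations of depth $j/p$ correspond bijectively to the irreducible representations of $\mathfrak K/\mathfrak U^{j+1}$ which contain one of the $(q-1)^p$ generic characters of $\mathfrak U^j/\mathfrak U^{j+1}$. All of the latter have dimension $d_j=(q-1)^{p-1}q^{(p-1)(j-1)/2}$.

There are none with central character $\omega$ unless $\omega$ has level $<j/p$. In that case their number is
\[ [\mathfrak K:F^\times\mathfrak U^j]\,(q-1)^p/d_j^2=p(q-1)q^{j-1-\lfloor j/p\rfloor}. \]
Twisting by $V_0$ multiplies this number by $q^{m-\lfloor j/p\rfloor}$. Hence
\[ f_w=f^{\rm nr}_\omega+\sum_jp(T-1)T^{j-1+m-2\lfloor j/p\rfloor}, \]
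summed over the $j$ prime to $p$ with $p\cdot\mathrm{level}(\omega)<j<p(m+1)$.

In Cases 1--3 we see that $f_w(1)=1-1/p$ exactly when $\omega=\bar\delta$, where $\bar\delta=0$ in Cases 2 and 3. For dependent $a,b$ this is the condition that $w$ is singular.

\emph{Case 4: $a$ and $b$ are independent.} Exchanging them if necessary, we assume that $a$ has level $s\geq1$. Let $E=F(x)$ with $x^p-x=a$, and let $\theta_0(y)=\psi(\Res_E(xb\,dy/y))$. A generator of the Galois group sends $x$ to $x+1$, so it multiplies $\theta_0$ by $(b\circ N_{E/F})^{\pm1}$. It follows that the parameters fixed by $a$ and $b$ are the
\[ \mu\otimes\Ind_E^F\theta_0^i,\qquad i\in\bF_p^\times, \]
where $i$ is unique and the character $\mu$ of $F^\times$ is unique modulo $\langle a,b\rangle$. The restriction of $\theta_0$ to $F^\times$ is $\Tr_{E/F}(x)\,b\in V$. So $\det\Ind_E^F\theta_0^i$ is the element $\epsilon\in V$ given by $\epsilon=0$ for $p>2$ and $\epsilon=a+b$ for $p=2$.

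\begin{lm}\label{lm:heis}
Let $\eta$ be the character $1+z\mapsto\psi(\Res(z\,b\,da))$ of $U^{m+1}$. Then $\theta_0=\eta\circ N_{E/F}$ on $U_E^{l+1}$.
\end{lm}

Assume the lemma for the moment. It shows that the depth is $\leq r$ if and only if $\mu=\eta^{-i}$ on $U^{m+1}$. For each $i$ there are $\sharp V$ such characters $\mu$ for which the central character is trivial on $t^\bZ k^\times$. They give $q^m/p$ representations.

For $u=1+zt+\dots\in U^1$ we have $u^p\equiv1+z^pt^p$ modulo $\fp^{2p}$. In particular $u^p\in U^{m+1}$. With $\Delta=\Res(t^pb\,da)$ we get
\[ \mu^p(u)=\eta(u^p)^{-i}=\psi(-iz^p\Delta)=\psi(-iz\Delta^{1/p}). \]
Thus the central character is $\bar\epsilon-i\Delta^{1/p}t^{-1}$, and
\[ f_w=\tfrac1pT^m\cdot\sharp\{i\in\bF_p^\times:\omega=\bar\epsilon-i\Delta^{1/p}t^{-1}\}. \]
We have $\Delta=-\sum_{i+j=p}ia_ib_j$, which is $-m\det[w]$ for $p>2$ and $a_1b_1$ for $p=2$. In both cases all $p-1$ values of $i$ contribute exactly when $w$ is singular. This completes (i) and (ii). For $p=2$ the degree of $f_w$ is $2$ in Cases 2 and 3 and at most $1$ otherwise, which is (iii).
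\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:heis}]
The form $b\,da$ lies in $\fp^{-2m}dt/t$. So $\eta$ is a character, and it is trivial on $U^{2m+1}$. The different of $E/F$ has exponent $(p-1)(s+1)$ and $s\leq p-1$, whence $\Tr(\fp_E^{l+1-s})\subseteq\fp^{m+1}$. Moreover $l+1\geq m+p\geq2m+1$ and $v_E(x)=-s$.

Write $y\in U_E^{l+1}$ as a truncated exponential $y=\sum_{j<p}v^j/j!$ with $v\in\fp_E^{l+1}$. Then $dy/y-dv$ is an integral multiple of $v^{p-1}dv$. This term contributes no residue after multiplication by $xb$, because $p(l+1)>s+pm$. Integrating by parts and using $dx=-da$, we get
\[ \Res_E(xb\,dy/y)=\Res_E(xb\,dv)=\Res_F(\Tr(v)\,b\,da)-\Res_F(\Tr(vx)\,db). \]
The last term vanishes since $\Tr(vx)\in\fp^{m+1}$.

On the other hand, $N_{E/F}(y)$ is the truncated exponential of $\Tr(v)\in\fp^{m+1}$, up to terms of degree $\geq p$ in the conjugates of $v$. The sum of these terms lies in $\fp^{l+1}$. Hence $N_{E/F}(y)\equiv1+\Tr(v)$ modulo $\fp^{2m+1}$, and the lemma follows.
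\end{proof}

\begin{rem}
The two sections can be checked against each other. Let $F=\bF_2((t))$, so that $r=3/2$. Lemma \ref{lm:sum} and the formulas above give $c_r=56/4=14$ for $\SL_2$ and $c_r=10$ for $\PGL_2$. In Theorem \ref{thm:formula}, the normalizer of the split torus has $e_r=4-2+4=6$ for both groups. Further, $e_r(\SL_2(F))=10-10+20-10+10=20$ and $e_r(\PGL_2(F))=10-10+16=16$. The differences are again $14$ and $10$.
\end{rem}

\subsection{Relation to varieties over $\bF_p$}\label{sec:univ}

We now let $q$ run through the powers of $p$. Recall the space $\cR$ from the introduction.

\begin{thm}\label{thm:univ}
The following families span the same $\bQ(q)$-subspace of $\cR$:
\begin{itemize}
\item[(i)] the functions $c_r(G_A(\bF_q((t))))$, for all $N$ and $A\subseteq\bF_p^N$;
\item[(ii)] the functions $c_{r'}(G(\bF_q((t))))$, for $G$ split semisimple and $r'\geq0$;
\item[(iii)] the functions $\sharp X(\bF_q)$, for $X$ a scheme of finite type over $\bF_p$.
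\end{itemize}
\end{thm}

\begin{proof}
Family (i) is part of (ii), which lies in the span of (iii) by Theorem \ref{thm:motivic} for $\bF_p((t))$. It remains to show that (iii) lies in the span $\cN$ of (i). Taking $N=1$ and $A=0$ shows that $\cN$ contains the constants.

Let $\ell_1,\dots,\ell_N$ be linear forms on $\bF_p^d$, repetitions allowed, and let $A$ be the image of $(\ell_i)\colon\bF_p^d\to\bF_p^N$. Since $\sharp V$ and $\sharp\cW$ are monomials in $q$, Lemma \ref{lm:sum} gives
\[ \sum_{w\in\cW^d}\prod_i\nu(\ell_i(w))\in\cN. \]
By repeating or omitting forms, we may replace each factor by any polynomial in $\nu(\ell_i(w))$ with coefficients in $\bQ(q)$. For large $q$ the finitely many polynomials of Proposition \ref{prop:nu} take distinct values. By Lagrange interpolation, the indicator functions of the singular elements, and for $p=2$ of the nuclear ones, are such polynomials in $\nu$. We conclude:
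\begin{itemize}
\item[($*$)] Impose on finitely many unknowns in $\cW$ finitely many conditions, each saying that a given $\bF_p$-linear combination is singular, non-singular or (for $p=2$) nuclear. Then the number of solutions lies in $\cN$.
\end{itemize}

We may assume that $X$ is affine. After introducing new variables, it is defined by equations of the forms $x_ix_j=x_h$ and $c_0+\sum_ic_ix_i=0$ with $c_i\in\bF_p$. We construct a system as in ($*$) whose number of solutions is $\sharp X(\bF_q)$ times a non-zero polynomial in $q$.

\emph{Case $p>2$.} We require all unknowns to be singular. Then $\omega=0$ for all their linear combinations, and the conditions depend only on the matrices $[w]$. Up to a monomial in $q$, we may therefore count solutions in $M_2(k)$. Note that two singular matrices have a singular sum if and only if they are orthogonal for the quadratic form $\det$.

Take unknowns $e_1,\dots,e_4$. Require $e_1+e_4$ to be non-singular and
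\[ e_1+e_2,\quad e_1+e_3,\quad e_2+e_4,\quad e_3+e_4,\quad e_1+e_2+e_3+e_4 \]
to be singular. This says that $\det(\sum y_ie_i)=c(y_1y_4-y_2y_3)$ for some $c\neq0$. Such quadruples are bases. They form a torsor under the similitude group of $\det$, which has order $2q^2(q-1)(q^2-1)^2$.

A singular matrix $u$ lies in $ke_j$ if and only if $u+e_i$ is singular for all $i\neq5-j$. So for each variable $x_i$ we can introduce unknowns $u_i\in ke_1$, $u_i'\in ke_2$ and $u_i''\in ke_3$. Require $u_i+u_i'+e_3+e_4$ and $u_i+e_2+u_i''+e_4$ to be singular. This says that $(u_i,u_i',u_i'')=(x_ie_1,x_ie_2,x_ie_3)$ for some $x_i\in k$. Now
\begin{align*}
x_ix_j=x_h&\iff u_h+u_i'+u_j''+e_4\text{ is singular},\\
c_0+\textstyle\sum_ic_ix_i=0&\iff c_0e_1+\textstyle\sum_ic_iu_i+e_4\text{ is singular}.
\end{align*}
For each quadruple $(e_i)$ the solutions thus correspond to the points of $X(k)$.

\emph{Case $p=2$.} Up to a constant we may count solutions in symmetric matrices. The nuclear ones form the radical of the polar form of $\det$. Take $e_1,e_2,e_4$ with $e_2$ nuclear, with $e_1$, $e_4$ and $e_1+e_2+e_4$ singular, and with $e_1+e_4$ non-singular. There are $(q^2-1)(q^2-q)$ such triples. Each is a basis with $\det(\sum y_ie_i)=c(y_1y_4+y_2^2)$, $c\neq0$.

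For $j=1,4$, a matrix $u$ lies in $ke_j$ if and only if $u$ and $u+e_j$ are singular. It lies in $ke_2$ if and only if it is nuclear. Introduce $u_i\in ke_1$, $u_i'\in ke_2$ and $u_i''\in ke_4$, and require $u_i+u_i'+e_4$ and $e_1+u_i'+u_i''$ to be singular. Then $(u_i,u_i',u_i'')=(x_ie_1,x_i^{1/2}e_2,x_ie_4)$ for some $x_i\in k$. The equation $x_ix_j=x_h$ says that $u_i+u_h'+u_j''$ is singular. Linear equations are expressed as before.
\end{proof}

\begin{cor}\label{cor:porc}
Let $\alpha$ be a Frobenius eigenvalue on $H^1$ of a smooth projective curve $X$ over $\bF_p$. Then for some $A$, a number in $\alpha p^\bZ$ occurs among the $\beta_i$ of Corollary \ref{cor:lef} for $G_A$ over $\bF_p((t))$. In particular, for every $p$ there is a split semisimple group $G$ with the following property: there is no modulus $e$ such that $c_r(G(\bF_{p^n}((t))))$ is, for large $n$, a polynomial in $p^n$ on each residue class of $n$ modulo $e$.
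\end{cor}

\begin{proof}
Clear denominators in an expression of $\sharp X(\bF_{p^n})$ by the functions (i). A non-zero polynomial in $p^n$ times $\sharp X(\bF_{p^n})$ involves the $n$-th power of an element of $\alpha p^\bZ$. So one of the functions (i) does as well. For the last assertion take an ordinary elliptic curve. Then no positive power of $\alpha$ lies in $p^\bZ$, whereas a function which is polynomial on residue classes has all $\beta_i^e\in p^\bZ$.
\end{proof}

\begin{rem}\label{rem:padic}
Let $F'$ be a finite extension of $\bQ_p$ with residue field $k$ and ramification index $\geq m+1$. Lemma \ref{lm:sum} holds over $F'$ with the same proof, a uniformizer taking the place of $t$. The numbers $\nu(w)$ count irreducible $p$-dimensional representations of the Weil group modulo its $(m+1)$-st upper ramification subgroup. By \cite{De} this quotient is the same for $F'$ and $k((t))$, compatibly with class field theory. Hence $c_r(G_A(F'))=c_r(G_A(k((t))))$, and Corollary \ref{cor:porc} also holds along the unramified extensions of $\bQ_p(p^{1/(m+1)})$.
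\end{rem}

\begin{thebibliography}{ABPS}\small
\bibitem[Ab]{Ab} V. Abrashkin, \emph{Ramification filtration of the Galois group of a local field}, Proc. St. Petersburg Math. Soc. III (1995).
\bibitem[ABPS]{ABPS} A.-M. Aubert, P. Baum, R. Plymen, M. Solleveld, \emph{Conjectures about $p$-adic groups and their noncommutative geometry}, Contemp. Math. 691 (2017).
\bibitem[BHP]{BHP} P. Baum, N. Higson, R. Plymen, \emph{Representation theory of $p$-adic groups: a view from operator algebras}, Proc. Sympos. Pure Math. 68 (2000).
\bibitem[BN]{BN} P. Baum, V. Nistor, \emph{Periodic cyclic homology of Iwahori-Hecke algebras}, K-Theory 27 (2002).
\bibitem[BB]{BB} P. Belkale, P. Brosnan, \emph{Matroids, motives, and a conjecture of Kontsevich}, Duke Math. J. 116 (2003).
\bibitem[BlB]{BlB} P. Blanc, J.-L. Brylinski, \emph{Cyclic homology and the Selberg principle}, J. Funct. Anal. 109 (1992).
\bibitem[Bl]{Bl} J. Block, \emph{Cyclic homology of filtered algebras}, K-Theory 1 (1987).
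\bibitem[BH]{BH} C. Bushnell, G. Henniart, \emph{The local Langlands conjecture for $\GL(2)$}, Springer, 2006.
\bibitem[BH2]{BH2} C. Bushnell, G. Henniart, \emph{Counting the discrete series for $\GL(n)$}, Bull. London Math. Soc. 39 (2007).
\bibitem[Ca]{Ca} H. Carayol, \emph{Repr\'esentations cuspidales du groupe lin\'eaire}, Ann. Sci. ENS 17 (1984).
\bibitem[Cr]{Cr} T. Crisp, \emph{Restriction to compact subgroups in the cyclic homology of reductive $p$-adic groups}, arXiv:1301.0487.
\bibitem[De]{De} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem[DL]{DL} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem[Fi]{Fi} J. Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. 193 (2021).
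\bibitem[GS]{GS} F. Gundlach, B. Seguin, \emph{Counting two-step nilpotent wildly ramified extensions of function fields}, arXiv:2502.18207.
\bibitem[Hei]{Hei} V. Heiermann, \emph{Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un groupe r\'eductif $p$-adique: le cas des groupes classiques}, Selecta Math. 17 (2011).
\bibitem[He1]{He1} G. Henniart, \emph{La conjecture de Langlands locale num\'erique pour $\GL(n)$}, Ann. Sci. ENS 21 (1988).
\bibitem[He2]{He2} G. Henniart, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques et de leurs sous-groupes distingu\'es cocompacts}, J. Algebra 236 (2001).
\bibitem[HN]{HN} N. Higson, V. Nistor, \emph{Cyclic homology of totally disconnected groups acting on buildings}, J. Funct. Anal. 141 (1996).
\bibitem[Iv]{Iv} A. Ivanov, \emph{Affine Deligne-Lusztig varieties of higher level and the local Langlands correspondence for $\GL_2$}, arXiv preprint, 2015.
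\bibitem[KP]{KP} T. Kaletha, G. Prasad, \emph{Bruhat-Tits theory: a new approach}, Cambridge, 2023.
\bibitem[KNS]{KNS} D. Kazhdan, V. Nistor, P. Schneider, \emph{Hochschild and cyclic homology of finite type algebras}, Selecta Math. 4 (1998).
\bibitem[KR]{KR} R. Kn\"orr, G. Robinson, \emph{Some remarks on a conjecture of Alperin}, J. London Math. Soc. 39 (1989).
\bibitem[LS]{LS} E. Lapid, M. Shusterman, \emph{Supercuspidal, discrete, and elliptic densities for reductive groups over non-archimedean local fields}, arXiv:2611.09555.
\bibitem[LRS]{LRS} G. Laumon, M. Rapoport, U. Stuhler, \emph{$\mathscr D$-elliptic sheaves and the Langlands correspondence}, Invent. Math. 113 (1993).
\bibitem[Lu]{Lu} G. Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).
\bibitem[MP]{MP} A. Moy, G. Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994); \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).
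\bibitem[vdP]{vdP} A. van der Poorten, \emph{Solution de la conjecture de Pisot sur le quotient de Hadamard de deux fractions rationnelles}, C. R. Acad. Sci. Paris 306 (1988).
\bibitem[Re]{Re} D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, SMF, 2010.
\bibitem[Sch]{Sch} P. Schneider, \emph{The cyclic homology of $p$-adic reductive groups}, J. reine angew. Math. 475 (1996).
\bibitem[Se]{Se} J.-P. Serre, \emph{Local fields}, Springer, 1979.
\bibitem[Si1]{Si1} A. Silberger, \emph{Introduction to harmonic analysis on reductive $p$-adic groups}, Princeton, 1979.
\bibitem[Si2]{Si2} A. Silberger, \emph{Special representations of reductive $p$-adic groups are not integrable}, Ann. of Math. 111 (1980).
\bibitem[So]{So} M. Solleveld, \emph{Endomorphism algebras and Hecke algebras for reductive $p$-adic groups}, J. Algebra 606 (2022).
\bibitem[Ta]{Ta} M. Tadi\'c, \emph{Notes on representations of non-archimedean $\SL(n)$}, Pacific J. Math. 152 (1992).
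\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques}, J. Inst. Math. Jussieu 2 (2003).
\bibitem[X1]{X1} \emph{Types for reductive $p$-adic groups}, arXiv:2612.43284.
\bibitem[X2]{X2} \emph{Construction of supercuspidal representations}, arXiv:2612.48707.
\bibitem[Yu1]{Yu1} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).
\bibitem[Yu2]{Yu2} J.-K. Yu, \emph{Smooth models associated to concave functions in Bruhat-Tits theory}, Panor. Synth\`eses 47 (2015).
\bibitem[Yu3]{Yu3} J.-K. Yu, \emph{Bruhat-Tits theory and buildings}, in: Ottawa lectures on admissible representations of reductive $p$-adic groups, AMS, 2009.
\end{thebibliography}
\end{document}
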